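\documentclass[12pt]{amsart}
\usepackage[left=20mm,right=20mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\A{\mathbb{A}}\def\C{\mathbb{C}}\def\R{\mathbb{R}}
\def\GL{\mathrm{GL}}\def\PGL{\mathrm{PGL}}\def\SL{\mathrm{SL}}
\def\SO{\mathrm{SO}}\def\PGSO{\mathrm{PGSO}}\def\Spin{\mathrm{Spin}}
\def\Std{\mathrm{Std}}\def\Ad{\mathrm{Ad}}\def\one{\mathbf{1}}
\def\cC{\mathcal{C}}\def\wM{\widetilde{M}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Hom}{Hom}

\title[The discrete spectrum of $G_2$ and the adjoint lifting]{On the discrete spectrum of $G_2$ and the adjoint lifting for $\GL_3$}
\author{Claude}
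\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the adjoint lift of every cuspidal representation of $\GL_3$ over a number field is automorphic, and that the whole discrete spectrum of every form of $G_2$ lifts to $\GL_8$. We also prove Arthur's multiplicity formula for every form of $G_2$ and every generic parameter which is not endoscopic. The proofs use the stable trace formula for $\PGSO_8$ with triality, and so depend on the twisted weighted fundamental lemma. The main new point is that the contributions of $G_2$ and $\SL_3$ to this formula cannot cancel.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a number field with ring of adeles $\A$. Arthur's conjecture describes the discrete automorphic spectrum of a reductive group over $k$ in terms of global parameters and local packets. For symplectic and orthogonal groups, Arthur \cite{Art13} obtained this description by realizing them as twisted endoscopic groups of $\GL_n$. For $G_2$, the role of $\GL_n$ is played by $\PGSO_8$ with its triality automorphism.

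The local theory is now available. Gan and Savin \cite{GS23} constructed the $L$-packets of $p$-adic $G_2$. Takanashi \cite{Tak26a} attached to each tempered parameter of $G_2$ a packet of $\PGSO_8$, and extended its members canonically to the twisted space. He showed that the twisted character identities for these packets imply the Hiraga--Ichino--Ikeda conjecture for $G_2$, and he proved the identities in \cite{Tak26b}.

Less is known globally. Globally generic cusp forms on $G_2$ can be lifted by theta correspondences \cite{GRS97,GJ01}. Chenevier and Gan \cite{CG25} used triality to obtain new cases of functoriality. Gan \cite{Gan25} applied the twisted trace formula to construct the adjoint lift of a cuspidal representation of $\GL_3$ which has a discrete series component. The multiplicity formula for split $G_2$ is proved in \cite{Tak26b} for the discrete generic parameters which come from $\PGL_3$ or $\SO_4$, and further work of Gan, Shin and Takanashi on $A$-packets is announced there.

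In this paper, we remove the local hypothesis from Gan's theorem and treat the generic parameters of $G_2$ which are not endoscopic. Like \cite{Art13} and \cite{Tak26b}, our results assume the twisted weighted fundamental lemma. We write $c(\pi)$ for the family of Satake parameters of $\pi$, taken up to finitely many places, and $\Std$ for the $7$-dimensional representation of $G_2(\C)$.

\begin{theorem}\label{thm:A}
Let $\tau$ be any cuspidal automorphic representation of $\GL_3(\A)$. Then $\Ad\,c(\tau)=c(\Pi)$ for a representation $\Pi$ of $\GL_8(\A)$ which is an isobaric sum of unitary cuspidal representations.
\end{theorem}

This includes the everywhere unramified Maass forms. For unitary $\tau$, it gives the exponent $\frac14-\frac1{130}$ towards the Ramanujan conjecture at almost all places (Corollary \ref{cor:ram}); the exponent in \cite{BB11} is $\frac5{14}$.

\begin{theorem}\label{thm:B}
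Let $G$ be a form of $G_2$ over $k$, and let $\pi$ be any discrete automorphic representation of $G(\A)$. Then $\one\oplus\Std\,c(\pi)$ is the family of an isobaric automorphic representation of $\GL_8(\A)$.
\end{theorem}

Let $L^2_c(G)$ be the part of the discrete spectrum with Satake family $c$. Endoscopic families are defined in Definition \ref{def:end}.

\begin{theorem}\label{thm:C}
Let $c$ be a Satake family for $G_2$ which is not endoscopic. Assume that $\Std\,c=c(\Pi)$, where $\Pi$ is an isobaric sum of unitary cuspidal representations. Let $G$ be a form of $G_2$ over $k$.
\begin{enumerate}
\item If $c$ is not the family of an automorphic representation of $\PGSO_8(\A)$, then $L^2_c(G)=0$.
\item Otherwise, at every place $v$ the parameter of $\Pi_v$ is $\Std\circ\phi_v$ for a unique parameter $\phi_v$ of $G_2$, and
\[
L^2_c(G)\cong\bigoplus_{\pi\in\bigotimes'_v\Pi_{\phi_v}(G)}\pi^{\oplus m(\pi)},\qquad m(\pi)=\prod_v\langle\pi_v,1\rangle .
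\]
\end{enumerate}
\end{theorem}

Here $\langle\pi_v,1\rangle$ is the dimension of the representation of the local component group attached to $\pi_v$. This is Arthur's formula for a parameter with trivial global component group. The hypotheses hold whenever $\Std\,c$ is the family of a unitary cuspidal representation of $\GL_7(\A)$.

The comparison of trace formulas follows \cite{Art13,Gan25,Tak26b}. Three points need new arguments.
\begin{itemize}
\item Every Satake parameter of $\SL_3$ is also a Satake parameter of $G_2$ inside $\Spin_8(\C)$. Without a discrete series component, test functions do not separate the two groups. We show instead that their contributions have the same sign.
\item We must exclude the other terms of the trace formulas without having a global Langlands group. We do so by comparing the three $8$-dimensional representations of $\Spin_8(\C)$.
\item We need the trace of triality on a space of automorphic forms. We prove multiplicity one for the relevant forms on $\PGSO_8$. The action of the full group $S_3$ then forces this trace to be the product of the canonical local traces of \cite{Tak26a}.
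\end{itemize}

These results fall short of a complete classification in two ways. We prove no multiplicity formula for non-generic parameters. Also, we do not prove that the lift in Theorem \ref{thm:B} always has the trivial character as a summand, as Arthur's conjecture predicts.

\subsection*{Outline of the paper}
\begin{itemize}
\item Section \ref{s:not} fixes the notation and the assumptions.
\item Section \ref{s:loc} collects the local results, and extends the character identities to the parameters which can occur in generic automorphic representations.
\item Section \ref{s:tf} recalls the trace formulas.
\item Section \ref{s:lift} proves Theorems \ref{thm:A} and \ref{thm:B}.
\item Section \ref{s:M} determines the relevant part of the discrete spectrum of $\PGSO_8$.
\item Section \ref{s:mult} proves Theorem \ref{thm:C}.
\end{itemize}

\section{Notation and assumptions}\label{s:not}

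\subsection{Groups}
Let $H$ be the split group of type $G_2$, and put $M=\PGSO_8$ and $J=\SL_3$. A form $G$ of $G_2$ is an inner form of $H$. It is split at all places except possibly some real ones, where it is compact.

Fix a pinning of $M$ with simple roots $\beta_1,\dots,\beta_4$, where $\beta_2$ is the central node. The group $S_3$ acts on $M$ and on $\widehat M=\Spin_8(\C)$ by pinned automorphisms. Let $\theta\in S_3$ have order $3$, and put $\wM=M\rtimes\theta$. The group $S_3$ permutes the three $8$-dimensional representations $r_1,r_2,r_3$ of $\widehat M$. Let $p\colon\SO_8\to M$ be the isogeny dual to $r_1$.

Let $\widehat T\subset\widehat M$ be the pinned torus. Let $s_0\in\widehat T^\theta$ be the value at a primitive cube root of unity of the fundamental coweight of the central node. We have
\[
\widehat H=\widehat M^{\theta},\quad r_i|_{\widehat H}=\one\oplus\Std,\qquad
\widehat J=\PGL_3(\C)=\widehat M^{s_0\theta},\quad r_i|_{\widehat J}=\Ad .
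\]
Both subgroups have maximal torus $\widehat T^\theta$; see \cite{Gan25}.

Each proper standard Levi subgroup $I$ of $H$ is $\GL_2$ or a split torus. It corresponds to an $S_3$-stable standard Levi subgroup $L$ of $M$ with $\widehat L^\theta=\widehat I$. The group $L$ is of type $A_1^3$, of type $A_1$, or a torus. We write $(I_0,L_0)$ for the pair of type $A_1^3$. Then
\[
L_0=\GL_2^3/\{(z_1,z_2,z_3)\in\GL_1^3\mid z_1z_2z_3=1\},
\]
and $S_3$ permutes the factors. The element $s_0$ is central in $\widehat L_0$, so $I_0$ is also the maximal Levi subgroup of $J$.

\subsection{Satake families}
For a group $G'$ with split quasi-split inner form, let $\cC(G')$ be the set of families of semisimple classes in $\widehat{G'}$, indexed by almost all places and taken up to finitely many places. A semisimple class in $\widehat H$ is determined by its image under $\Std$, so we regard $\cC(H)$ as a subset of $\cC(M)$. This subset is fixed pointwise by $S_3$, and it contains the image of $\cC(J)$.

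A family for $\GL_n$ is \emph{automorphic} if it is the family of an isobaric representation. That representation and its cuspidal summands are then unique \cite{JS81}, and we identify it with the family. It is \emph{generic} if the summands are unitary. Given $\widehat{G'}\to\widehat M$, we say that $c\in\cC(M)$ \emph{comes from} $G'$ if it is the image of the family of an automorphic representation of $G'(\A)$.

\begin{definition}\label{def:end}
A family $c\in\cC(H)$ is \emph{endoscopic} if one of the following holds.
\begin{itemize}
\item[(A)] $\Std\,c=\one\boxplus\tau\boxplus\tau^\vee$, with $\tau$ isobaric on $\GL_3$ and of trivial central character.
\item[(B)] $\Std\,c=\Ad\,\tau_1\boxplus(\tau_1\boxtimes\tau_2^\vee)$, with $\tau_1,\tau_2$ isobaric on $\GL_2$ and of equal central characters.
\end{itemize}
\end{definition}

The right-hand sides are automorphic by \cite{GJ78,Ram00}. These are the families which come from $\PGL_3$ and from $\SO_4$. A family which comes from a proper Levi subgroup of $H$ or of $J$ is of type (B).

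We use throughout the following facts from \cite{LS19}. Cusp forms restrict to cusp forms along a central morphism such as $p$. Also, every cuspidal representation of $J$ occurs in the restriction of a cuspidal representation of $\GL_3$.

\subsection{Assumptions}
We assume the twisted weighted fundamental lemma. It underlies \cite{MW16}, \cite{Art13} (completed in \cite{AGIKMS}), \cite{Xu18} and \cite{Tak26b}; see the introduction of \cite{Tak26b} for its present status.

All trace formulas are taken for one archimedean infinitesimal character at a time, and we omit it from the notation. The spectral sums are then finite on each test function.

\section{Local packets and character identities}\label{s:loc}

In this section, $F$ is a completion of $k$.

\subsection{Packets}
A parameter $\phi$ of $H$ is \emph{almost tempered} if the exponents of $\Std\circ\phi$ lie in $(-\frac12,\frac12)$. Local components of generic automorphic representations of $\GL_7$ have exponents in this interval \cite{JS81}.

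\begin{lemma}\label{lem:par}
\begin{enumerate}
\item A parameter $\phi$ of $H$ is determined by $\Std\circ\phi$.
\item Let $\phi^M$ be a parameter of $M$ such that $r_1\circ\phi^M$ and $r_2\circ\phi^M$ contain the trivial representation. Then $\phi^M$ is conjugate to a parameter of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \cite{Lar94,Gri95}; see \cite[Lemma 3.57]{Tak26a}. For (2), the invariants in a semisimple orthogonal representation form a non-degenerate subspace. Hence $\phi^M$ fixes a unit vector in $r_1$ and a unit vector in $r_2$. The group $\Spin_8(\C)$ is transitive on such pairs, with stabilizer $G_2(\C)$.
\end{proof}

Let $\phi$ be almost tempered. Let $\Pi_\phi(H)$ be the packet of Gan--Savin or of Langlands, and put
\[
S\Theta_\phi=\sum_{\pi\in\Pi_\phi(H)}\langle\pi,1\rangle\tr\pi .
\]
If $F$ is $p$-adic and $\phi$ is tempered, let $\Pi_\phi(M)$ be the distinguished packet of \cite[Proposition 3.58]{Tak26a}. In the other cases, let $\Pi_\phi(M)$ be the packet given by the Langlands classification. This makes sense, because a proper Levi subgroup of $M$ is a quotient of a product of general linear groups by a central split torus.

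Suppose that $\phi$ is not tempered, or that $F$ is archimedean and $\phi$ is not discrete. Then $\phi$ factors through a proper Levi subgroup $\widehat I$; in the non-tempered case we take the centralizer of the exponent. Let $\sigma_I$ and $\sigma_L$ be the corresponding representations of $I(F)$ and $L(F)$. They are irreducible, essentially tempered and generic.

\begin{lemma}\label{lem:ind}
In this situation, $i_I^H(\sigma_I)$ and $i_L^M(\sigma_L)$ are the multiplicity-free sums of the members of $\Pi_\phi(H)$ and $\Pi_\phi(M)$. Moreover $S\Theta_\phi=\tr i_I^H(\sigma_I)$.
\end{lemma}

\begin{proof}
For tempered archimedean $\phi$, this is the definition of the packets. In the non-tempered case we need the irreducibility of two standard modules. Each root of $\widehat M$ is a sum of two weights of $r_1$. So the exponent takes values in $(0,1)$ on the roots of the unipotent radicals, for both groups. A standard module with such an exponent and with generic inducing data is irreducible, by \cite{HM07,HO13} for $p$-adic $F$ and by \cite{SV80} for archimedean $F$.
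\end{proof}

\begin{proposition}\label{prop:pack}
\begin{enumerate}
\item Every $\Sigma\in\Pi_\phi(M)$ is $S_3$-invariant.
\item No non-empty proper subset of $\Pi_\phi(M)$ has a stable sum of characters.
\item Let $\rho$ be the parameter of a generic unitary representation of $\GL_7(F)$. Let $\Sigma$ be an irreducible representation of $M(F)$. Assume that, for all $a\in S_3$, the constituents of $\Sigma^a\circ p$ lie in the $L$-packet of $\SO_8(F)$ with standard parameter $\one\oplus\rho$. Then $\rho=\Std\circ\phi$ for a unique $\phi$, and $\Sigma\in\Pi_\phi(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\phi$ is not tempered, the packet is a singleton attached to an $S_3$-fixed parameter, and (1) and (2) are clear. So let $\phi$ be tempered in the proofs of (1) and (2).

(1) For $p$-adic $F$, this is \cite[Proposition 6.6]{Tak26a}. Let $F$ be archimedean. The parametrization of the packet in \cite{She08} is equivariant under pinned automorphisms. So it suffices to show that each involution $a\in S_3$ acts trivially on $\pi_0(S_\phi/Z(\widehat M))$, where $S_\phi$ is the centralizer of $\phi$ in $\widehat M$.

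By symmetry, we may assume that $a$ fixes $r_1$. Then $a$ is conjugation by a lift of the reflection in the $\widehat H$-fixed vector $e$ of $r_1$. Let $U\ni e$ be the space of invariants of $r_1\circ\phi$. An element $x\in S_\phi$ preserves $U$, and the reflection is trivial on $U^\perp$. Hence $a(x)x^{-1}\in\Spin(U)$. This subgroup of $S_\phi$ is connected if $\dim U\geq2$, and central if $\dim U=1$.

(2) For archimedean $F$, see \cite{She79}. For $p$-adic $F$, the restrictions of the members to $\SO_8(F)$ are pairwise disjoint and lie in one $L$-packet \cite[\S4]{Xu18}. A stable distribution restricts to a stable distribution. A stable combination of the characters in a tempered packet of $\SO_8(F)$ is a multiple of their sum \cite{Art13}. This gives the claim.

(3) Suppose that $F$ is $p$-adic and $\rho$ is tempered. Then $\Sigma$ is tempered, and the standard $\gamma$-factors of all $\Sigma^a$ vanish at $0$. By \cite[Proposition 3.58]{Tak26a}, $\Sigma$ lies in a distinguished packet $\Pi_\phi(M)$, whose standard parameter is $\one\oplus\Std\circ\phi$.

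In the other cases, the Langlands classification gives a parameter $\phi^M$ of $\Sigma$. It is compatible with the parametrization for $\SO_8$; for $p$-adic Levi subgroups, see \cite[\S3.5]{Tak26a}. Thus $r_i\circ\phi^M=\one\oplus\rho$ for all $i$, and Lemma \ref{lem:par} applies.
\end{proof}

Since $H^2(S_3,\C^\times)=0$, an $S_3$-invariant irreducible representation $\Sigma$ extends to $M(F)\rtimes S_3$. The two extensions differ by the sign character, so they agree on $\wM(F)$. This is the \emph{canonical extension} $\widetilde\Sigma$ of \cite[\S6]{Tak26a}.

\subsection{Transfer}
The elliptic endoscopic groups of $\wM$ are $H$, $J$ and $\SO_4$, and the dual group of $\SO_4$ lies in $\widehat H$ \cite{Gan25}. We write $f^H$ and $f^J$ for transfers of a test function $f$ on $\wM(F)$, with the measures of \cite{MW16,Tak26b}. The transfer factor for $H$ is identically $1$ \cite[\S9]{Tak26a}.

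Since $s_0$ is central in $\widehat L_0$, the data for $H$ and $J$ induce the same endoscopic datum $I_0$ of $L_0\rtimes\theta$. So the transfer factor for $J$ is constant on pairs in $I_0\times(L_0\rtimes\theta)$, and we normalize it to be $1$ there. Evaluation at a $k$-rational pair shows that the product of these local factors is the canonical adelic factor. Transfer commutes with constant terms \cite[I.3]{MW16}, so
\begin{equation}\label{eq:const}
(f^J)_{I_0}=(f^H)_{I_0}
\end{equation}
at the level of orbital integrals on $I_0(F)=\GL_2(F)$.

\begin{proposition}\label{prop:ecr}
For every almost tempered $\phi$, we have
\[
\sum_{\Sigma\in\Pi_\phi(M)}\tr\widetilde\Sigma(f)=S\Theta_\phi(f^H).
\]
\end{proposition}

\begin{proof}
For $p$-adic $F$ and tempered $\phi$, this is the first main theorem of \cite{Tak26b}.

For $F=\R$ and discrete $\phi$, the parameter is also discrete for $M$ \cite{Tak26b}. The identity is then the endoscopic character identity of Kaletha and Mezo \cite{KM26} for the group $M\rtimes S_3$ and the element $1\rtimes\theta$. It involves extensions of the $\Sigma$ to $M(\R)\rtimes S_3$, and these restrict to the canonical ones.

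In the remaining cases, we use Lemma \ref{lem:ind}. If $L=L_0$, then $\sigma_L=\sigma_I\otimes\sigma_I\otimes\sigma_I$, and we let $S_3$ permute the factors. The twisted character at $(g_1,g_2,g_3)\rtimes\theta$ is the character of $\sigma_I$ at the cyclic product of the $g_i$, which is the norm. Otherwise $I=L/(1-\theta)Z(L)$, the norm is the quotient map, and $\sigma_L$ is the pullback of $\sigma_I$. We then let $S_3$ act trivially on its space.

In both cases, the twisted character of $\sigma_L$ is the transfer of the character of $\sigma_I$. The induced action of $S_3$ on $i_L^M(\sigma_L)$ preserves each constituent, by Lemma \ref{lem:ind} and Proposition \ref{prop:pack}(1). It therefore gives the canonical extensions. The identity follows, since transfer commutes with constant terms.
\end{proof}

For an irreducible representation $\tau$ of $\GL_3(F)$, let $\Theta_\tau$ be the character of $\tau|_{J(F)}$. It is stable.

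\begin{lemma}\label{lem:test}
\begin{enumerate}
\item Every test function on $H(F)$ is a transfer $f^H$.
\item Let $F$ be $p$-adic and let $\tau^0$ be essentially square-integrable. There is an $f$ with $f^H=0$ such that, for generic $\tau$, the value $\Theta_\tau(f^J)$ is $1$ if $\tau|_J\cong\tau^0|_J$ and is $0$ otherwise.
\item Let $\tau$ be generic and not essentially square-integrable. There is a non-zero representation $X(\tau)$ of $H(F)$, of finite length and with stable character, such that $\Theta_\tau(f^J)=\tr X(\tau)(f^H)$ for all $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[I.4.11]{MW16}, the image of transfer consists of the families of stable orbital integrals which are invariant under the automorphisms of the endoscopic data and compatible along Levi subgroups. Our data have no outer automorphisms. This gives (1); see also \cite[Corollary 4.8]{Gan25}.

It also shows that any cuspidal function on $J(F)$ is $f^J$ for some $f$ with $f^H=0$. Take a pseudo-coefficient of a constituent of $\tau^0|_J$. A generic $\tau$ is either essentially square-integrable or fully induced from a proper parabolic subgroup, so (2) follows.

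In (3), $\tau$ is fully induced from $\GL_2\times\GL_1$. Hence $\tau|_J=i_{I_0}^J(\sigma)$ for an irreducible representation $\sigma$ of $I_0(F)$. Put $X(\tau)=i_{I_0}^H(\sigma)$ and apply \eqref{eq:const}.
\end{proof}

\section{The trace formulas}\label{s:tf}

For a connected group $G'$ and $c\in\cC(G')$, let $I^{G'}_c$ be the $c$-part of the discrete part of the trace formula. Let $S^{G'}_c$ be its stable analogue, and define $I^{\wM}_c$ in the same way; see \cite[\S3.3]{Art13}. We recall two properties.

First, these distributions are combinations of traces on representations induced from the discrete spectra of Levi subgroups. If $c$ does not come from a proper Levi subgroup, then $L^2_c(G')$ is cuspidal and $I^{G'}_c$ is its character. In the same way, $I^{\wM}_c$ is then the trace on $L^2_c(M)$ twisted by the action of $\theta$ on functions.

Second, each distribution has a stabilization
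\begin{equation}\label{eq:stab}
I_c(f)=\sum_{G'}\iota(G')\sum_{c'\mapsto c}S^{G'}_{c'}(f^{G'}),\qquad \iota(G')>0,
\end{equation}
over the elliptic endoscopic groups \cite{Art03}, \cite[X.8]{MW16}. These groups are as follows.
\begin{itemize}
\item For a form $G$ of $G_2$: the groups $H$, $\PGL_3$ and $\SO_4$, with $\iota(H)=1$.
\item For $\wM$: the groups $H$, $J$ and $\SO_4$, with $\iota(H)=1$.
\item For $M$: the group $M$, and the split group $M'$ with $\widehat{M'}=\SL_2(\C)^4/\mu_2$.
\item For $J$: the group $J$, and the norm one tori of cyclic cubic fields.
\end{itemize}
The group $\PGL_3$ has no proper elliptic endoscopic group. Those of $\SO_4$, $M'$ and $J$ are tori, and their Satake families transfer by automorphic induction \cite{LL79,AC89}. So for these four groups, $S^{G'}_{c'}\neq0$ implies that $c'$ is the family of an automorphic representation of $G'(\A)$. We obtain the following lemma.

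\begin{lemma}\label{lem:tf}
Let $c\in\cC(H)$ be non-endoscopic, and let $G$ be a form of $G_2$. Then $I^G_c$ is the character of $L^2_c(G)$, and
\begin{align}
I^G_c(f)&=S^H_c(f^H),\label{eq:G}\\
I^{\wM}_c(f)&=S^H_c(f^H)+\iota(J)\sum_{c'\mapsto c}S^J_{c'}(f^J).\label{eq:tw}
\end{align}
If $c$ does not come from $M'$, then $I^M_c$ is stable.
\end{lemma}

\begin{lemma}\label{lem:aut}
If $I^{\wM}_c\neq0$, then $r_1(c)$ is automorphic.
\end{lemma}

\begin{proof}
The family $c$ comes from a cuspidal representation of a Levi subgroup of $M$, possibly $M$ itself. Its restriction along $p$ contains a cuspidal representation of a Levi subgroup of $\SO_8$. The standard lift of the latter is automorphic by \cite[Theorem 1.5.2]{Art13}.
\end{proof}

\section{The liftings to $\GL_8$}\label{s:lift}

We call $c\in\cC(H)$ \emph{monomial} if it is the image of the family of the automorphic induction $\mathrm{AI}(\chi)$ of a Hecke character of a cyclic cubic field. Let $\eta$ be a cubic character attached to that field, and let $\gamma$ generate its Galois group. Then
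\[
r_1(c)=\eta\boxplus\eta^2\boxplus\mathrm{AI}(\chi/\chi^\gamma)\boxplus\mathrm{AI}(\chi^\gamma/\chi).
\]
Thus $r_1(c)$ is automorphic whenever $c$ is endoscopic or monomial. The next proposition handles all other families.

\begin{proposition}\label{prop:pos}
Let $c\in\cC(H)$ be neither endoscopic nor monomial, and assume that $I^{\wM}_c=0$. Then $S^H_c=0$, and no cuspidal representation of $J(\A)$ has a family which maps to $c$.
\end{proposition}

\begin{proof}
By \eqref{eq:G}, $D^H=S^H_c$ is the character of $L^2_c(H)$. No family $c'\mapsto c$ comes from a proper Levi subgroup or an endoscopic torus of $J$. Hence $D^J=\sum_{c'\mapsto c}S^J_{c'}$ is the character of the cuspidal representation $\bigoplus_{c'}L^2_{c'}(J)$. Both characters are stable, and \eqref{eq:tw} reads
\begin{equation}\label{eq:zero}
D^H(f^H)+\iota(J)D^J(f^J)=0 .
\end{equation}

By stability, $D^J$ is invariant under conjugation by $\GL_3(\A)$. For a cuspidal representation $\tau$ of $\GL_3(\A)$, the restriction $\tau|_J$ is multiplicity-free, and $\GL_3(\A)$ permutes its constituents transitively. Therefore
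\[
D^J=\sum_{\tau\in\mathcal T}a_\tau\prod_v\Theta_{\tau_v},\qquad a_\tau>0,
\]
where $\mathcal T$ is a set of cuspidal representations with disjoint restrictions. Their local components are generic.

Suppose that $D^H\neq0$ or $\mathcal T\neq\emptyset$. Choose a finite set of places $S$, containing the archimedean ones, such that the fundamental lemma holds outside $S$ and one of the representations which occur is unramified outside $S$. We use the unit of the spherical Hecke algebra outside $S$, and discard the representations on which it vanishes.

For $\tau\in\mathcal T$, let $d(\tau)\subset S$ be the set of places where $\tau$ is essentially square-integrable. These places are finite, as $\GL_3(\R)$ and $\GL_3(\C)$ have no discrete series. If $\mathcal T$ is empty, put $S_0=\emptyset$. Otherwise choose $\tau^0\in\mathcal T$ such that $S_0=d(\tau^0)$ is maximal under inclusion.

For $v\in S_0$, take the function $f_v$ of Lemma \ref{lem:test}(2) for $\tau^0_v$. For $v\in S\setminus S_0$, let $f_v$ be arbitrary. The only $\tau$ which contribute are those with $\tau_v|_J\cong\tau^0_v|_J$ for all $v\in S_0$; call this subset $\mathcal T_0$. By maximality, $d(\tau)=S_0$ for all $\tau\in\mathcal T_0$. So Lemma \ref{lem:test}(3) applies to $\tau$ at each place of $S\setminus S_0$, and \eqref{eq:zero} becomes
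\begin{equation}\label{eq:pos}
\epsilon\,D^H(f^H)+\iota(J)\sum_{\tau\in\mathcal T_0}a_\tau\prod_{v\in S\setminus S_0}\tr X(\tau_v)(f_v^H)=0 .
\end{equation}
Here $\epsilon=1$ if $S_0=\emptyset$, and $\epsilon=0$ otherwise.

By Lemma \ref{lem:test}(1), this holds for every test function on $\prod_{v\in S\setminus S_0}H(k_v)$. The left-hand side is a combination of irreducible characters of this group with non-negative coefficients, not all zero. Only finitely many of them have fixed vectors under a given compact open subgroup at the finite places. This contradicts the linear independence of characters.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $c=c(\pi)$. We may assume that $c$ is neither endoscopic nor monomial. Since $L^2_c(G)\neq0$, Lemma \ref{lem:tf} gives $S^H_c\neq0$. Hence $I^{\wM}_c\neq0$ by Proposition \ref{prop:pos}. By Lemma \ref{lem:aut}, $r_1(c)=\one\oplus\Std\,c$ is automorphic.
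\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume that $\tau$ is unitary. Let $c\in\cC(H)$ be the image of its family, so that $r_1(c)=\Ad\,c(\tau)$. The restriction of $\tau$ contains a cuspidal representation of $J(\A)$. So either $c$ is endoscopic or monomial, or $I^{\wM}_c\neq0$ by Proposition \ref{prop:pos}. In each case $r_1(c)$ is the family of an isobaric representation $\Pi$.

It remains to see that the summands of $\Pi$ are unitary. As $\tau$ is unitary, its Satake eigenvalues at $v$ have absolute values $q_v^{\delta_v},1,q_v^{-\delta_v}$ with $\delta_v\geq0$. Suppose that a summand of $\Pi$ is a unitary representation twisted by $|\det|^e$, with real $e\neq0$. Then $2\delta_v\geq|e|$ for almost all $v$, and hence $|\tr c(\tau_v)|\geq q_v^{|e|/2}-2$. This contradicts the convergence of $\sum_v|\tr c(\tau_v)|^2q_v^{-s}$ for $s>1$ \cite{JS81}.
\end{proof}

\begin{corollary}\label{cor:ram}
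For a unitary cuspidal representation $\tau$ of $\GL_3(\A)$, we have $\delta_v\leq\frac14-\frac1{130}$ for almost all $v$.
\end{corollary}

\begin{proof}
The bound of \cite{LRS99} for the summands of $\Pi$ gives $2\delta_v\leq\frac12-\frac1{8^2+1}$.
\end{proof}

\section{The discrete spectrum of $\PGSO_8$}\label{s:M}

From now on, $c\in\cC(H)$ is not endoscopic and $\Pi=\Std\,c$ is generic. Thus
\begin{equation}\label{eq:three}
r_1(c)=r_2(c)=r_3(c)=\one\boxplus\Pi .
\end{equation}

\subsection{Exclusion of the other terms}

\begin{lemma}\label{lem:excl}
The family $c$ does not come from $J$, from $M'$, or from a proper Levi subgroup of $M$.
\end{lemma}

\begin{proof}
\emph{The group $J$.} Suppose that $\one\boxplus\Pi=\Ad\,c(\tau)$. The partial $L$-function of the left-hand side has a pole at $s=1$, since that of $\Pi$ does not vanish there. If $\tau$ is cuspidal, then $L^S(s,\tau\times\tau^\vee)/\zeta^S(s)$ has no such pole. So $\tau$ is not cuspidal, and $c$ is of type (B), a contradiction.

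\emph{The group $M'$.} A family which comes from $M'$ is given by isobaric representations $\tau_1,\dots,\tau_4$ of $\GL_2$ with a common central character. The three families $r_i(c)$ are
\[
(\tau_a\boxtimes\tau_b^\vee)\boxplus(\tau_d\boxtimes\tau_e^\vee),
\]
for the three partitions $\{a,b\}\sqcup\{d,e\}$ of $\{1,2,3,4\}$ into pairs. The trivial character is a summand of $\tau_a\boxtimes\tau_b^\vee$ only if $\tau_a$ and $\tau_b$ have a common cuspidal summand. As the central characters agree, this forces $\tau_a\cong\tau_b$.

By \eqref{eq:three}, each of the three partitions contains an isomorphic pair. Three pairs chosen in this way have a common index or form a triangle. In either case three of the $\tau_i$ are isomorphic, say to $\tau$. If $\tau'$ is the fourth, then $\Pi=\Ad\,\tau\boxplus(\tau\boxtimes\tau'^\vee)$. So $c$ is of type (B), a contradiction.

\emph{Levi subgroups.} It suffices to treat the maximal ones. The one of type $A_1^3$ is a Levi subgroup of $M'$, so it has been excluded. The other three are of type $A_3$ and are permuted by $S_3$. Since $S_3$ fixes $c$, we may take the one with dual group
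\[
\{(g,z)\in\GL_4(\C)\times\C^\times\mid\det g=z^2\},\qquad r_2=g\oplus g^\vee,\quad r_3=z^{-1}g\oplus zg^\vee .
\]
Suppose that $c$ is given by an isobaric representation $\tau$ of $\GL_4$ and a Hecke character $\chi$, where $\tau$ has central character $\chi^2$. By \eqref{eq:three} for $r_2$ and $r_3$, both $\one$ and $\chi$ are summands of $\tau$.

If $\chi=\one$, write $\tau=\one\boxplus\tau_3$. If $\chi\neq\one$, write $\tau=\one\boxplus\chi\boxplus\tau_2$ and put $\tau_3=\chi^{-1}\boxplus\tau_2$. In both cases $\tau_3$ has trivial central character and $\Pi=\one\boxplus\tau_3\boxplus\tau_3^\vee$. So $c$ is of type (A), a contradiction.
\end{proof}

In particular, $c$ is the family of an automorphic representation of $M(\A)$ if and only if $L^2_c(M)\neq0$, and this space is cuspidal.

\subsection{Multiplicity one}
Assume that $L^2_c(M)\neq0$. Restriction along $p$ gives cusp forms on $\SO_8$ with standard lift $\one\boxplus\Pi$. We use \cite[Theorems 1.5.2 and 2.2.4]{Art13} in the following form.

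The summands of $\one\boxplus\Pi$ are distinct and of orthogonal type. The corresponding part of the discrete spectrum of $\SO_8$ is the \emph{multiplicity-free} sum of those $\sigma=\bigotimes_v\sigma_v$ such that each $\sigma_v$ lies in the $L$-packet of $\one\oplus\Pi_v$, and such that the character $\langle\cdot,\sigma\rangle$ of the global component group is trivial.

The summand $\one$ removes both the multiplicity two and the ambiguity by the outer automorphism which occur in general. At non-tempered places, the induced representations in Arthur's packets are irreducible by \cite[\S2.14]{MW12} and \cite{SV80}. So these packets are $L$-packets.

\begin{lemma}\label{lem:comp}
At each place $v$, the parameter of $\Pi_v$ is $\Std\circ\phi_v$ for a unique almost tempered $\phi_v$. Every irreducible $\Sigma\subset L^2_c(M)$ satisfies $\Sigma_v\in\Pi_{\phi_v}(M)$.
\end{lemma}

\begin{proof}
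For $a\in S_3$, the representation $\Sigma^a$ also occurs in $L^2_c(M)$. Some constituent of $\Sigma^a\circ p$ is cuspidal with standard lift $\one\boxplus\Pi$. The others are conjugate to it under $M(\A)$, and conjugation preserves $L$-packets. Now apply Proposition \ref{prop:pack}(3).
\end{proof}

The next argument is a variant of the restriction method of Xu \cite{Xu18}.

\begin{proposition}\label{prop:one}
The space $L^2_c(M)$ is multiplicity-free.
\end{proposition}

\begin{proof}
The similitude character identifies $M(\A)/M(k)p(\SO_8(\A))$ with $\A^\times/k^\times\A^{\times2}$. So we view the group $Y$ of quadratic Hecke characters as a group of characters of $M(\A)$. Twisting by $\omega\in Y$ replaces $r_2(c)$ by $r_2(c)\otimes\omega$. Let $Y_c$ be the stabilizer of $c$ in $Y$. Each $\omega\in Y_c$ is a summand of $\one\boxplus\Pi$, so $Y_c$ is finite. Put $M^+=\bigcap_{\omega\in Y_c}\ker\omega$.

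Let $V$ be the space of cusp forms in $L^2_c(M)$, and let $V^+$ be the subspace of forms supported on $M^+$. Since $V$ is stable under multiplication by $Y_c$, it is induced from $V^+$. Hence
\begin{equation}\label{eq:frob}
\Hom_{M(\A)}(\Sigma,V)=\Hom_{M^+}(\Sigma,V^+).
\end{equation}

We claim that restriction to $\SO_8(\A)$ is injective on $V^+$. Let $\varphi\in V^+$ restrict to zero. Let $K$ be a compact open subgroup at the finite places which fixes $\varphi$. Then $\varphi$ vanishes on the open subgroup $M(k)p(\SO_8(\A))K$. Let $Y_K\subset Y$ be the finite group of characters trivial on this subgroup. Then
\[
\sum_{\omega\in Y_K}\omega\varphi=0 .
\]
The form $\omega\varphi$ has Satake family $c\otimes\omega$. Separating the families, we get $\sum_{\omega\in Y_K\cap Y_c}\omega\varphi=0$. Each term of this sum equals $\varphi$, so $\varphi=0$. This proves the claim.

For $\omega\in Y_c\setminus\{\one\}$, let $s_\omega$ be the element of the global component group which is $-1$ exactly on the summands $\one$ and $\omega$. Conjugation by $M(k_v)$ changes the Whittaker datum. The formula for this change (\cite[\S10]{GGP12}, \cite{Kal13}) gives
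\[
\langle s_\omega,\sigma^g\rangle=\omega(g)\langle s_\omega,\sigma\rangle,\qquad g\in M(\A).
\]

The restriction $\Sigma\circ p$ is multiplicity-free, and $M(\A)$ permutes its constituents transitively. For the finite places, see \cite[Proposition 8.3.1]{GT19}; at the archimedean places, the image of $p$ has index at most $2$. By the last formula, the constituents $\sigma$ with $\langle s_\omega,\sigma\rangle=1$ for all $\omega$ form at most one $M^+$-orbit.

By the claim and Arthur's theorem, only these constituents can map non-trivially to $V^+$. So an element of \eqref{eq:frob} is determined by its restriction to one such $\sigma$. Again by the claim and Arthur's theorem, $\Hom_{\SO_8(\A)}(\sigma,V^+)$ has dimension at most one.
\end{proof}

\begin{theorem}\label{thm:M}
If $L^2_c(M)\neq0$, then it is the sum of all members of $\bigotimes'_v\Pi_{\phi_v}(M)$, each with multiplicity one. Moreover,
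\begin{equation}\label{eq:twisted}
I^{\wM}_c(f)=\prod_v\ \sum_{\Sigma_v\in\Pi_{\phi_v}(M)}\tr\widetilde\Sigma_v(f_v).
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:comp} and Proposition \ref{prop:one}, $L^2_c(M)$ is the sum over a non-empty subset $\mathcal A$ of the global packet. By Lemmas \ref{lem:tf} and \ref{lem:excl}, its character is stable.

Fix a place $v$ and the components $\Sigma^v$ away from $v$. By linear independence of characters away from $v$, the set of $\Sigma_v$ with $\Sigma_v\otimes\Sigma^v\in\mathcal A$ has a stable sum of characters. By Proposition \ref{prop:pack}(2), this set is empty or is all of $\Pi_{\phi_v}(M)$. Any two members of the global packet differ at finitely many places, so $\mathcal A$ is the whole packet.

The group $S_3$ acts on functions on $M(k)\backslash M(\A)$. Each $\Sigma\in\mathcal A$ is $S_3$-invariant by Proposition \ref{prop:pack}(1), and it has multiplicity one. So $S_3$ preserves its space of automorphic forms, and this extends $\Sigma$ to $M(\A)\rtimes S_3$.

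A second extension is the tensor product of local extensions, chosen to fix the spherical vector at almost all places. The two extensions differ by a character of $S_3$, which is trivial on $\theta$. Thus the twisted trace on $\Sigma$ is $\prod_v\tr\widetilde\Sigma_v(f_v)$. Summing over $\mathcal A$ and using Lemma \ref{lem:excl}, we obtain \eqref{eq:twisted}.
\end{proof}

\section{The multiplicity formula for $G_2$}\label{s:mult}

Let $G$ be a form of $G_2$. If $G$ is split at $v$, put $\Pi_\phi(G)=\Pi_\phi(H)$. If $G(k_v)$ is compact and $\phi$ is discrete, let $\Pi_\phi(G)$ consist of the irreducible representation $E_\phi$ with the infinitesimal character of $\phi$, and put $\langle E_\phi,1\rangle=1$. If $G(k_v)$ is compact and $\phi$ is not discrete, the packet is empty. In all cases,
\begin{equation}\label{eq:inner}
S\Theta_\phi(f^H)=\sum_{\pi\in\Pi_\phi(G)}\langle\pi,1\rangle\tr\pi(f)
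\end{equation}
for test functions $f$ on $G(k_v)$. In the compact case, this is \cite{She79} together with Lemma \ref{lem:ind}. The sign in Shelstad's identity is $+1$, because the symmetric space of $H(\R)$ has dimension $8$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Lemma \ref{lem:excl}, the terms for $J$ in \eqref{eq:tw} vanish. Hence
\[
S^H_c(f^H)=I^{\wM}_c(f).
\]
By Lemma \ref{lem:test}(1), this identity determines $S^H_c$.

If $c$ is not the family of an automorphic representation of $M(\A)$, the right-hand side is zero. Then $S^H_c=0$, and $L^2_c(G)=0$ by Lemma \ref{lem:tf}. This proves (1).

Otherwise, Lemma \ref{lem:comp} gives the parameters $\phi_v$. Theorem \ref{thm:M} and Proposition \ref{prop:ecr} give
\[
S^H_c=\prod_vS\Theta_{\phi_v}.
\]
By Lemma \ref{lem:tf} and \eqref{eq:inner}, the character of $L^2_c(G)$ is
\[
\prod_v\ \sum_{\pi_v\in\Pi_{\phi_v}(G)}\langle\pi_v,1\rangle\tr\pi_v .
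\]
Part (2) follows from the linear independence of characters.
\end{proof}

The theorem contains a Jacquet--Langlands correspondence for $G_2$.

\begin{corollary}
Let $c$ be as in Theorem \ref{thm:C}, and let $\pi\subset L^2_c(G)$ be irreducible.
\begin{enumerate}
\item The representation $\Pi$ is the lift of $\pi$ to $\GL_7$ at every place.
\item At each place where $G$ is compact, replace $\pi_v$ by any discrete series representation of $H(\R)$ with the same infinitesimal character. The resulting representation of $H(\A)$ is cuspidal, and has the same multiplicity as $\pi$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:C}(2) to $G$ and to $H$. The archimedean component groups are abelian, so they do not affect $m(\pi)$. The space $L^2_c(H)$ is cuspidal, because $c$ does not come from a proper Levi subgroup.
\end{proof}

\end{document}
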